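\documentclass[12pt, a4paper]{amsart}

\usepackage{amsmath, amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\title[Determinant approximation along all chains]{Determinant approximation fails maximally\\ for lattices in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L10, 20C07}
\keywords{approximation, Fuglede--Kadison determinant}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\providecommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\fk}[1]{\det\nolimits_{\mathcal{R}(#1)}}

\begin{document}

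\begin{abstract}
For \(n \ge 7\), we construct elements of the integral group ring of \(\SL_n(\F_q[t])\) that become unipotent in every finite quotient but have arbitrarily large Fuglede--Kadison determinant. So for these finitely presented lattices, determinant approximation fails along every residual chain, and by the largest possible margin. It also fails along every residual chain of a finitely presented metabelian group. Finally, every finitely generated, residually finite, large group has a residual chain along which it fails for an invertible operator.
\end{abstract}

\maketitle

\section{Introduction}

This article determines how badly the following conjecture, attributed to W.\,L\"uck \cite[Question~13.52]{Lueck:book}, can fail. A \emph{residual chain} in a group is a descending sequence of finite index normal subgroups with trivial intersection. For a matrix \(A\) over \(\Q G\), we write \(R_A\) for the right multiplication operator on \(\ell^2\)-spaces. Its Fuglede--Kadison determinant \(\fk{G} R_A\) is the exponential of the integral of \(\log\) over \((0,\infty)\) against the spectral measure of \(|R_A|\).

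\begin{conjecture} \label{conj}
For every residual chain \((G_i)\) in \(G\) and every matrix \(A\) over \(\Q G\), the reductions \(A_i\) over \(\Q(G/G_i)\) satisfy
\[ \lim_{i \to \infty} \fk{G/G_i} R_{A_i} = \fk{G} R_A. \]
\end{conjecture}

H.\,Kammeyer \cite{Kammeyer:counterexample} recently refuted the conjecture. He found an element of the integral Heisenberg group ring with determinant \(2\) whose reductions along the \(3\)-adic congruence chain have determinant at most \(\sqrt[3]{5}\). Our main result replaces this one chain by all finite quotients, and both numbers by the extreme values.

\begin{theorem} \label{thm:main}
Let \(q\) be a prime power, let \(n \ge 7\), and let \(G = \SL_n(\F_q[t])\). For all \(C > 1\) and \(0 < \varepsilon < 1\), there is \(A \in \Z G\) with \(R_A\) injective such that \(A - 1\) is nilpotent in \(\Z(G/N)\) for every finite index normal subgroup \(N\), and the reductions \(A_N\) satisfy
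\[ \fk{G/N} R_{A_N} = 1, \quad \text{whereas} \quad \fk{G} R_A \ge \max\{C, \lVert R_A \rVert^{1-\varepsilon}\}. \]
\end{theorem}

The group \(G\) is a finitely presented \cite{Rehmann-Soule} lattice in \(\SL_n(\F_q(\!(t^{-1})\!))\). Neither side of the theorem can be improved. An integral matrix over a finite group has determinant at least one, because the product of the nonzero eigenvalues of \(A^*A\) is a positive integer. On the other side, we have \(\fk{G} R_A \le \lVert R_A \rVert\). Equality would force \(A^*A\) to be a scalar, and then all the determinants would agree.

Asymptotically, the same collapse occurs for amenable groups.

\begin{theorem} \label{thm:metabelian}
Let \(G\) be a countable residually finite group that contains \((\Z/2 \wr \Z)^4\). There are square matrices \(A\) over \(\Z G\) with \(\fk{G} R_A\) arbitrarily large such that every residual chain satisfies
\[ \lim_{i \to \infty} \fk{G/G_i} R_{A_i} = 1. \]
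In particular, this happens for a finitely presented metabelian group.
\end{theorem}

One might hope to save Conjecture~\ref{conj} by requiring \(R_A\) to be invertible. This is not possible either. Recall that a group is \emph{large} if a finite index subgroup maps onto a nonabelian free group. Examples are the nonabelian free groups and all lattices in \(\SL_2(\R)\).

\begin{theorem} \label{thm:invertible}
Let \(G\) be finitely generated, residually finite, and large. There are \(a,b,c \in G\) and a residual chain \((G_i)\) such that for every integer \(m \ge 2\) and
\[ A = (2-a-b)(1-mc)(2-a-b) \in \Z G, \]
the operator \(R_A\) is invertible and
\[ \limsup_{i \to \infty} \fk{G/G_i} R_{A_i} \le 4 < 4m = \fk{G} R_A. \]
Moreover, \(G\) embeds in a two-generator residually finite group in which the same holds along every residual chain.
\end{theorem}

\subsection{Motivation for the results}

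A counterexample along one chain leaves open that a better chain recovers the determinant. Theorem~\ref{thm:main} shows that no such repair is possible, since \(A\) and \(1\) have the same characteristic polynomial in every finite quotient. This affects two standard applications of the conjecture.

The first is the approximation of the \emph{\(\ell^2\)-torsion}
\[ \rho^{(2)}(G \curvearrowright X) = \sum_{k \ge 0} (-1)^{k+1} \log \fk{G} d_k^{(2)} \]
of a free cocompact \(G\)-CW complex by finite coverings. It was conjectured in \cite[Conjecture~1.11.(1)]{Lueck:growth} and refuted along the \(3\)-adic Heisenberg chain in \cite{Kammeyer:counterexample}. The second is the computation of the entropy of the action of \(G\) on \(X_A = \widehat{\Z G/\Z G A}\) by counting periodic points, as in \cite{Deninger-Schmidt}.

\begin{theorem} \label{thm:torsion}
Let \(G\) be as in Theorem~\ref{thm:main} and let \(C > 0\).
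\begin{enumerate}[label=\textup{(\roman*)}]
\item There is a simply connected free cocompact \(G\)-CW complex \(X\) such that every finite index normal subgroup \(N\) satisfies
\[ \rho^{(2)}(G \curvearrowright X) - \frac{\rho^{(2)}(\{1\} \curvearrowright N \backslash X)}{[G:N]} \ge C. \]
\item There is \(A \in \Z G\) such that \(X_A\) has finite entropy at least \(C\) for every sofic approximation, while \(0\) is its only point with finite orbit.
\end{enumerate}
\end{theorem}

\subsection{History of the conjecture}

We refer to \cite{Kammeyer:counterexample} for a detailed account. The counterexample given there rests on J.\,Boschheidgen's discovery \cite{Boschheidgen} that the difference of the two Heisenberg generators is nilpotent on a proportion tending to \(p/(p+1)\) of the regular representation modulo \(p^i\), for odd primes \(p\). The exact limit \(2^{1/(p+1)}\) for Kammeyer's element along these chains is reported in \cite[Appendix~J.5]{EPOCH}.

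In the positive direction, determinants are approximated for units of \(\ell^1 G\) by C.\,Deninger and K.\,Schmidt \cite[Theorem~6.1]{Deninger-Schmidt}, and for units of the full group \(C^*\)-algebra by D.\,Kerr and H.\,Li \cite[Theorem~7.3]{Kerr-Li}. Kammeyer points out that these arguments do not cover units of the group von Neumann algebra, and his own operator is not invertible. Theorem~\ref{thm:invertible} settles this case. It shows that the full \(C^*\)-algebra cannot be replaced by the reduced one in the theorem of Kerr and Li.

Kammeyer also asks about lattices in semisimple Lie groups. Theorem~\ref{thm:invertible} treats the large ones along a suitable chain, and Theorem~\ref{thm:main} treats the function field analogue of \(\SL_n(\Z)\) along all chains. We have not been able to decide whether the conjecture fails along every residual chain of \(\SL_n(\Z)\) itself, as our construction needs an infinite abelian torsion subgroup. We also leave open the cases \(3 \le n \le 6\) of Theorem~\ref{thm:main}, and whether \(R_A\) can be made invertible in that theorem.

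\subsection{Background on the counterexamples}

Fourier transformation turns certain group ring elements into machines operating on random tapes. This technique goes back to W.\,Dicks and T.\,Schick \cite{Dicks-Schick} and T.\,Austin \cite{Austin}, and we use a variant of \L.\,Grabowski's Turing dynamical systems \cite{Grabowski:turing}. In \cite{Grabowski:large}, Grabowski produces small singular values from long computations.

Finite quotients of the group only see periodic tapes. So we look for a machine that halts on every periodic input but runs forever with positive probability. As in P.\,Hooper's immortality problem \cite{Hooper}, it has to halt from all configurations, not only from initial ones. Our machine runs a Euclidean algorithm on two sequences, in the spirit of the Berlekamp--Massey algorithm \cite{Massey}, and thereby produces longer and longer constant runs. A random pair of sequences can sustain this indefinitely, but a periodic pair cannot.

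Different computations of such a machine merge, a difficulty noted in \cite{Grabowski:large}. We deal with it by touring the whole tree of merging computations. This idea is familiar from reversible computing \cite{LMT}, and we implement it with an observation of J.\,D\'enes \cite{Denes}. The last step, from a nilpotent element \(T\) to \(1-mT\), is Kammeyer's.

\subsection{Outline of the article}

Section~\ref{sec:machines} translates machines into group ring elements. Theorem~\ref{thm:main} is proven in Sections~\ref{sec:finite} and~\ref{sec:infinite}. Sections~\ref{sec:metabelian}, \ref{sec:invertible}, and~\ref{sec:torsion} contain the proofs of Theorems~\ref{thm:metabelian}, \ref{thm:invertible}, and~\ref{thm:torsion}.

We use the following standard facts. The determinant of a matrix does not change when the group is enlarged \cite[Theorem~3.14]{Lueck:book}, and neither do norm, injectivity, or invertibility. On invertible operators, the determinant is multiplicative, equals one on unipotents, and takes the value \(|e^{\operatorname{tr} x}|\) on \(e^x\) \cite{Fuglede-Kadison}. For integral matrices and residual chains, \cite[Proposition~5.47]{Kammeyer:book} gives
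\begin{equation} \label{eq:limsup}
1 \le \limsup_{i \to \infty} \fk{G/G_i} R_{A_i} \le \fk{G} R_A.
\end{equation}
Since determinants depend only on the trace, we may compute them with left instead of right multiplication.

\section{Machines in the group ring} \label{sec:machines}

Let \(p\) be a prime, let a countable group \(\Lambda\) act linearly on a countable \(\F_p\)-vector space \(M\), and set \(\Gamma = M \rtimes \Lambda\). Let \(X = \operatorname{Hom}(M,\F_p)\) be the compact dual group with the contragredient action. Fix a finite set \(\Sigma\) of \emph{states} and endow \(Y = X \times \Sigma\) with the product \(\mu\) of the Haar probability measure and the counting measure. The group \(\Lambda \times \operatorname{Sym}(\Sigma)\) acts on \(Y\) preserving \(\mu\). A point is \emph{periodic} if its orbit is finite. A \emph{cone} is a subset of \(Y\) invariant under scalar multiplication of \(\F_p^\times\) on \(X\).

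\begin{definition}
A \emph{machine} is a map \(\varphi \colon D \to Y\) such that \(D \subseteq Y\) is a finite disjoint union of clopen cones, on each of which \(\varphi\) agrees with an element of \(\Lambda \times \operatorname{Sym}(\Sigma)\), and such that \(\varphi(\xi) \notin \F_p^\times \xi\) for all \(\xi \in D\). A point is \emph{immortal} if all iterates of \(\varphi\) are defined on it, and \emph{mortal} otherwise. We write \(Y_\infty\) for the closed set of immortal points.
\end{definition}

\begin{proposition} \label{prop:translation}
For every machine, there is a \((\Sigma \times \Sigma)\)-matrix \(T\) over \(\Z[\frac1p]\Gamma\) with the following properties. Let \(m \ge 2\) be an integer such that \(\frac{m}{p}T\) is integral, and set \(A = 1 - mT\).
\begin{enumerate}[label=\textup{(\roman*)}]
\item The operator \(R_A\) is injective, \(\lVert R_A \rVert \le m+1\), and
\[ \fk{\Gamma} R_A \ge (m-1)^{\mu(Y_\infty)}. \]
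\item If all periodic points are mortal, then \(T\) is nilpotent over every finite quotient of \(\Gamma\).
\item If all periodic points in some open set of full measure are mortal, then \(\fk{\Gamma/\Gamma_i} R_{A_i} \to 1\) along every residual chain.
\end{enumerate}
\end{proposition}

\begin{proof}
Sending \(v \in M\) to the function \(\xi \mapsto \exp(2\pi \mathrm{i}\, \xi(v)/p)\) identifies \(\C M\) with the locally constant functions on \(X\), and the von Neumann algebra of \(M\) with \(L^\infty(X)\). So a Borel set \(U \subseteq Y\) defines a diagonal projection matrix \(e_U\) of trace \(\mu(U)\). If \(U\) is a clopen cone, the Fourier coefficients are Galois invariant, whence \(e_U\) has entries in \(\Z[\frac1p]M\). We regard \(\gamma \in \Lambda \times \operatorname{Sym}(\Sigma)\) as a group element times a permutation matrix, so that \(\gamma e_U \gamma^{-1} = e_{\gamma U}\).

By compactness and the condition \(\varphi(\xi) \notin \F_p^\times \xi\), we can partition \(D\) into clopen cones \(U_1, \dots, U_r\) such that \(\varphi\) agrees on \(U_j\) with an element \(\gamma_j\) and \(\gamma_j U_j \cap U_j = \emptyset\). Let \(\tau_j\) be the involution of \(Y\) that exchanges \(\xi\) and \(\varphi(\xi)\) for each \(\xi \in U_j\) and fixes all other points. It is implemented by the unitary
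\[ w_j = \gamma_j e_{U_j} + \gamma_j^{-1} e_{\gamma_j U_j} + 1 - e_{U_j} - e_{\gamma_j U_j}. \]
We define
\[ \sigma = \tau_1 \cdots \tau_r, \qquad W = w_1 \cdots w_r, \qquad T = W e_D. \]
Then \(\lVert T \rVert \le 1\) in every unitary representation, and \(W e_U W^{-1} = e_{\sigma U}\). The bijection \(\sigma\) preserves \(\mu\). It also preserves each component of the graph on \(Y\) with edges \(\{\xi, \varphi(\xi)\}\), and hence it preserves \(Y_\infty\).

(i) Let \(Z_\infty \supseteq Y_\infty\) be the union of the \(\sigma\)-orbits contained in \(D\). Cut every other orbit after each visit to \(Y \setminus D\), and let \(Z_k\) be the union of the resulting segments of finite length \(k\). By Poincar\'e recurrence, the sets \(Z_1, Z_2, \dots, Z_\infty\) partition \(Y\) up to a null set. For \(\xi \in D\), the points \(\xi\) and \(\sigma\xi\) lie in the same part, so all the projections \(e_{Z_k}\) commute with \(T\).

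For finite \(k\), we have \(T^k e_{Z_k} = 0\). So this block of \(A\) is invertible with determinant one. On the range of \(e_{Z_\infty}\), the operator \(T\) is unitary, so \(A\) is bounded below by \(m-1\). Summing the spectral measures of the blocks gives the assertion.

(ii) Let \(N \trianglelefteq \Gamma\) have finite index. The finite set \(Y_N = (M \cap N)^\perp \times \Sigma\) is invariant, so it consists of periodic points. Decomposing under \(M\) gives
\[ \C(\Gamma/N)^\Sigma = \bigoplus_{\xi \in Y_N} V_\xi \]
with summands of equal dimension. We have \(T V_\xi \subseteq V_{\sigma\xi}\) for all \(\xi\), and \(T V_\xi = 0\) for \(\xi \notin D\).

The component of a mortal point of \(Y_N\) is a finite tree with exactly one vertex outside \(D\). On this tree, \(\sigma\) is a product of the transpositions along the edges, each occurring once. Such a product is a single cycle \cite{Denes}, because each successive factor joins two different cycles of the partial product. So the \(\sigma\)-orbit of every mortal point of \(Y_N\) leaves \(D\). Hence \(T\) is nilpotent on the sum of the \(V_\xi\) with \(\xi\) mortal. This proves (ii).

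(iii) Let \(\mu_N\) be the uniform measure on \(Y_N\) of total mass \(|\Sigma|\). The ordinary determinant of \(A\) on \(\C(\Gamma/N)^\Sigma\) is an integer congruent to \(1\) modulo \(p\), hence nonzero. The mortal summands contribute the factor one, so
\[ 1 \le \fk{\Gamma/N} R_{A_N} \le (m+1)^{\mu_N(Y_\infty)}. \]
Along a residual chain, \(\mu_{\Gamma_i}\) converges weakly to \(\mu\), as one sees on Fourier coefficients. If \(U\) is the given open set, then \(\mu_{\Gamma_i}(Y_\infty) \le \mu_{\Gamma_i}(Y \setminus U)\). This tends to zero because \(Y \setminus U\) is a closed null set.
\end{proof}

\section{The finite determinants} \label{sec:finite}

In this section, we define the machine for Theorem~\ref{thm:main} and show that all periodic points are mortal. Let \(p\) be the characteristic of \(\F_q\) and set
\[ \cO = \F_p[u, u^{-1}, (u-1)^{-1}], \qquad \Lambda = \{\gamma \in \operatorname{GL}_2(\cO) \colon \det \gamma \in \langle u, u-1 \rangle\}. \]

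\begin{proposition} \label{prop:embedding}
The group \(\Gamma = \cO^2 \rtimes \Lambda\) embeds in \(\SL_7(\F_p[t])\).
\end{proposition}

\begin{proof}
Let \(g(u) = u(u-1)(u+t) - 1\). Then \(\cO \cong \F_p[t][u]/(g)\) is free of rank three over \(\F_p[t]\). The norms of \(u\) and \(u-1\) are \(-g(0) = 1\) and \(-g(1) = 1\). The determinant of \(\gamma \in \Lambda\) over \(\F_p[t]\) is the norm of \(\det\gamma\), hence one. So \(\Gamma\) is a subgroup of \(\F_p[t]^6 \rtimes \SL_6(\F_p[t]) \le \SL_7(\F_p[t])\).
\end{proof}

We use a single state, so that \(Y = X\) and \(T\) is a group ring element. A point of \(X\) is a pair \((x,y)\) of \emph{tapes}, meaning elements of the \(\cO\)-module \(\operatorname{Hom}(\cO,\F_p)\). Since \(\Lambda\) is closed under inverse transposition, its transformations of \(X\) are exactly the multiplications by matrices from \(\Lambda\).

The \emph{letters} of a tape \(x\) are the values \(x_j = x(u^j)\) for \(j \in \Z\), so \((ux)_j = x_{j+1}\). The powers of \(u\) are linearly independent, so under \(\mu\) the letters of \(x\) and \(y\) are independent and uniformly distributed. We write \(\partial x = x_0 - x_{-1}\) and define \(\varphi(x,y)\) by four mutually exclusive rules:
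\[
\begin{array}{lll}
\text{(a)} & (ux, u^{-1}y) & \text{if } x_{-1} = x_0 = 0 \text{ and } y_{-2} = y_{-1} \ne 0, \\
\text{(b)} & (ux, y) & \text{if } x_{-1} = x_0 \ne 0, \\
\text{(c)} & (x, uy) & \text{if } \partial x \ne 0 \text{ and } y_{-1} = y_0 \ne 0, \\
\text{(d)} & (\lambda x - y, x) & \text{if } \partial x \ne 0 \text{ and } \partial y \ne 0, \text{ where } \lambda = \partial y/\partial x.
\end{array}
\]
If no rule applies, \(\varphi\) is undefined.

This is a machine. The conditions, including the value of \(\lambda\), define clopen cones. Suppose \(\varphi(x,y) = \kappa (x,y)\) with \(\kappa \in \F_p^\times\). In case (b), the letter at \(-1\) shows \(\kappa = 1\). So \((u-1)x = 0\), and \(x = 0\) because \(u-1\) is a unit, a contradiction. In cases (a) and (c), the same argument applies to \(y\). In case (d), we have \(\partial(\lambda x - y) = 0 \ne \kappa\, \partial x\).

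We call \((x,y)\) a \emph{corner} if rule (d) applies, and a \emph{good} corner if in addition \((x_{-1},y_{-1}) \ne (0,0)\). The \emph{run length} of a tape is
\[ r(x) = \sup\{k \ge 1 \colon x_{-k} = \dots = x_{-1}\} \in \{1, 2, \dots, \infty\}. \]

\begin{proposition} \label{prop:round}
Let \((x,y)\) be a corner and let \(z = \lambda x - y\). Let \(j \in \{1, 2, \dots, \infty\}\) be the first positive index with \(z_j \ne z_{j-1}\).
\begin{enumerate}[label=\textup{(\roman*)}]
\item If the machine reaches another corner, then \(j\) is finite, the next corner is \((u^j z, x)\), and \(r(u^j z) \ge \min\{r(x), r(y)\} + 1\).
\item If \((x,y)\) is good and \(j < r(x)\), then the machine reaches another corner, and this corner is good.
\end{enumerate}
\end{proposition}

\begin{proof}
Rule (d) leads to \((z,x)\), and \(z_{-1} = z_0\) by the choice of \(\lambda\). So \(z_i = z_0\) whenever \(-\min\{r(x),r(y)\} \le i < j\), which gives the inequality. If \(j = \infty\), only rules (a) and (b) can apply from now on. So assume \(j < \infty\).

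If \(z_0 \ne 0\), rule (b) applies \(j\) times and leads to the corner \((u^j z, x)\). If \(z_0 = 0\), the machine halts unless rule (a) applies \(j\) times, which is the case if and only if
\[ x_{-j-1} = \dots = x_{-1} \ne 0. \]
It then arrives at \((u^j z, u^{-j}x)\), from where rule (c) applies \(j\) times and leads to \((u^j z, x)\). This proves (i).

If \((x,y)\) is good, then \((z_0, x_{-1}) = (\lambda x_{-1} - y_{-1}, x_{-1}) \ne (0,0)\). So if \(z_0 = 0\) and \(j < r(x)\), the displayed condition holds. As \(z_{j-1} = z_0\), the new corner is good.
\end{proof}

Let \((x^\nu, y^\nu)\) for \(\nu = 0, 1, \dots\) be the successive corners of a forward orbit and set \(k_\nu = \min\{r(x^\nu), r(y^\nu)\}\). Since \(y^{\nu+1} = x^\nu\), Proposition~\ref{prop:round} gives \(k_{\nu+1} \ge k_\nu\) and \(k_{\nu+2} \ge k_\nu + 1\). Thus
\begin{equation} \label{eq:growth}
k_\nu \ge k_0 + \lfloor \nu/2 \rfloor.
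\end{equation}

\begin{proposition} \label{prop:mortal}
Every periodic point is mortal.
\end{proposition}

\begin{proof}
Consider a finite \(\Lambda\)-orbit and choose \(\ell \ge 1\) such that the scalars \(u^\ell\) and \((u-1)^\ell\) fix it pointwise. The letters of any tape \(x\) occurring in the orbit are \(\ell\)-periodic. If they are all equal, then all letters of \((u-1)x\) vanish, and so do those of \((u-1)^\ell x = x\). Hence no such tape contains \(\ell\) consecutive equal nonzero letters. It follows that none of the rules (a), (b), (c) can be repeated forever.

Rules (a) and (b) cannot follow one another, and neither can follow (c). So an immortal point of the orbit would pass through infinitely many corners. At a corner, both sequences of letters are nonconstant and \(\ell\)-periodic, whence \(k_\nu < \ell\) for all \(\nu\). This contradicts \eqref{eq:growth}.
\end{proof}

\section{The infinite determinant} \label{sec:infinite}

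We now run the same machine on random tapes.

\begin{proposition} \label{prop:immortal}
We have \(\mu(Y_\infty) > 0\).
\end{proposition}

\begin{proof}
Let \(E\) be the set of good corners with \(r(x), r(y) \ge 4\). It has positive measure and is defined in terms of letters of nonpositive index. Pick a random point of \(E\) and reveal all its letters of nonpositive index. We claim that at each corner the machine reaches, the letters of nonpositive index are known, while the letters of positive index are independent and uniform, conditionally on what has been revealed.

This is true at the start. Suppose it is true at the corner \((x,y)\). Then \(\lambda\) and all \(z_i\) with \(i \le 0\) are known. The letters \(z_i = \lambda x_i - y_i\) and \(x_i\) with \(i \ge 1\) are again independent and uniform. We reveal \(z_1, z_2, \dots\) up to the stopping time \(j\). This determines the letters of nonpositive index of \((u^j z, x)\) and leaves the others independent and uniform. The claim follows.

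The argument also shows that \(j \ge k\) has conditional probability \(p^{1-k}\). By Proposition~\ref{prop:round}\,(ii) and \eqref{eq:growth}, the \(\nu\)-th corner is therefore the last one with probability at most \(p^{-3-\lfloor \nu/2 \rfloor}\). These numbers sum to at most \(\frac12\), so \(\mu(Y_\infty) \ge \frac12 \mu(E)\).
\end{proof}

This suffices to make the determinant arbitrarily large. To obtain the exponent \(1-\varepsilon\), we redirect most of the mortal points.

\begin{proposition} \label{prop:amplify}
For every \(\delta > 0\), there is a machine on \(X\) for which all periodic points are mortal and the immortal points have measure at least \(1-\delta\).
\end{proposition}

\begin{proof}
Every nonzero element of \(\cO^2\) has an infinite \(\Lambda\)-orbit, so \(\Lambda\) acts ergodically on \(X\). Hence there are \(\gamma_1 = 1, \gamma_2, \dots, \gamma_s \in \Lambda\) such that \(\bigcup_j \gamma_j^{-1} Y_\infty\) has measure at least \(1 - \delta/2\). The domains \(D_k\) of the iterates \(\varphi^k\) are clopen cones decreasing to \(Y_\infty\). Fix \(k\) with \(s\,\mu(D_k \setminus Y_\infty) \le \delta/2\).

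Define \(\psi = \varphi\) on \(D_{k+1}\). For \(\xi \notin D_k\), define \(\psi(\xi) = \gamma_j \xi\) for the least \(j\) with \(\gamma_j \xi \in D_k\), if there is one. Elsewhere, \(\psi\) is undefined. Then \(\psi\) is a machine with values in \(D_k\). After its first step, every \(\psi\)-orbit follows a \(\varphi\)-orbit. So periodic points are mortal by Proposition~\ref{prop:mortal}.

The points of \(Y_\infty\) remain immortal for \(\psi\). So \(\xi\) is immortal for \(\psi\) whenever some \(\gamma_j\xi\) lies in \(Y_\infty\) and none lies in \(D_k \setminus Y_\infty\). These points have measure at least \(1-\delta\).
\end{proof}

To complete the proof of Theorem~\ref{thm:main}, apply Proposition~\ref{prop:translation} to this machine with \(\delta = \varepsilon/2\). We obtain \(A = 1 - mT \in \Z\Gamma\), where \(m\) is any sufficiently large power of \(p\). By Proposition~\ref{prop:embedding}, we may regard \(\Gamma\) as a subgroup of \(G\). The image of \(\Gamma\) in \(G/N\) is a finite quotient of \(\Gamma\), so \(A_N\) is unipotent and has determinant one. On the other hand, \(R_A\) is injective, and for large \(m\) we have
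\[ \fk{G} R_A \ge (m-1)^{1-\varepsilon/2} \ge \max\{C, (m+1)^{1-\varepsilon}\} \ge \max\{C, \lVert R_A \rVert^{1-\varepsilon}\}. \]

\section{Failure for a metabelian group} \label{sec:metabelian}

In this section, we prove Theorem~\ref{thm:metabelian}. For \(\Gamma = (\Z/2 \wr \Z)^4\), a point of \(X\) consists of four bi-infinite binary tapes, and \(\Lambda = \Z^4\) shifts them independently. So any finite automaton with one read-only head on each tape defines a machine. To ensure \(\varphi(\xi) \ne \xi\), we add a bit to the state that changes in every step.

Call a tape \emph{regular} if it has zeros arbitrarily far in both directions. It is then a concatenation of blocks \(01^v\), and we call \(v \ge 0\) the \emph{value} of the block. Let \(v_i\) be the value of the block under head \(i \in \Z/4\). We need two subroutines.

To \emph{advance} a head, move it right to the next zero. To \emph{test} whether \(v_i - v_j\) equals a given integer of modulus at most two, move both heads left until they read zero, move them right together as long as both next letters are one, and then inspect the next three letters on both tapes. A test leaves both heads in their blocks. On regular tapes, both subroutines terminate even when started in an intermediate state.

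The automaton stores \(i \in \Z/4\) in its state and runs the following program, in which \(k\) stands for \(v_{i+3}\).
\begin{enumerate}[start=0, label=\arabic*.]
\item Halt unless \(v_{i+1} = k-2\) and \(v_{i+2} = k-1\).
\item Advance head \(i\). If \(v_i = k+1\), go to line 4.
\item Advance head \(i+1\). If \(v_{i+1} \ne k-2\), go to line 1.
\item Advance head \(i+2\). If \(v_{i+2} \ne k-1\), go to line 1. Otherwise halt.
\item Advance head \(i+2\) until \(v_{i+2} = k-1\). Replace \(i\) by \(i+1\) and go to line 0.
\end{enumerate}
So head \(i\) searches for a longer block, while two other heads serve as a clock. If the automaton starts at line 0 and returns to it, then \(k\) has grown by one and the test in line 0 is passed again.

\begin{proposition} \label{prop:automaton}
For this machine, \(\mu(Y_\infty) > 0\), and all periodic points in some open set of full measure are mortal.
\end{proposition}

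\begin{proof}
Start at line 0 with \(i = 0\), all heads on zeros, and \((v_1,v_2,v_3) = (3,4,5)\). This is a set of positive measure. Each advance reveals a new independent block, which has value \(v\) with probability \(2^{-v-1}\). So a pass beginning at line 1 leads to line 4 with probability \(2^{-k-2}\), and it halts with probability at most \(2^{-k+1} \cdot 2^{-k}\). The probability of halting before line 4 is reached is thus at most the quotient \(2^{3-k}\). Since \(\sum_{k \ge 5} 2^{3-k} = \frac12\), we get \(\mu(Y_\infty) > 0\).

Let \(U\) be the set of points for which each tape contains a zero and the automaton either halts or reaches the beginning of line 0. This set is open. Almost surely, the tapes are regular and every value occurs arbitrarily far to the right on each of them. Then the searches in lines 1 and 4 cannot go on forever, whatever the initial state. So \(U\) has full measure.

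The tapes of a periodic point of \(U\) are regular. Once the test in line 0 has been passed, the values \(k-2\) and \(k-1\) recur periodically on tapes \(i+1\) and \(i+2\). So the automaton either halts in line 3 or returns to line 0 with a larger \(k\). The values on periodic tapes are bounded, so it eventually halts.
\end{proof}

A residual chain in \(G\) intersects \(\Gamma\) in a residual chain. So parts (i) and (iii) of Proposition~\ref{prop:translation} give the first assertion of Theorem~\ref{thm:metabelian}. For the second, consider
\[ B = \F_2[u, u^{-1}, (u+1)^{-1}] \rtimes \langle u, u+1 \rangle. \]
This group arises from G.\,Baumslag's finitely presented metabelian group \cite{Baumslag} by making one generator an involution. It is finitely generated and linear, hence residually finite, and it contains \(\Z/2 \wr \Z\). So we can take \(G = B^4\).

\section{Failure for invertible operators} \label{sec:invertible}

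We turn to Theorem~\ref{thm:invertible}. Let \(F\) be free on \(a,b,c\), and set \(K = \langle a,b \rangle\), \(d = 2-a-b\), and \(A = d(1-mc)d\).

The element \((a+b)^k\) is a sum of \(2^k\) distinct words of length \(k\). So it has norm at most \((k+1)2^{k/2}\) by Haagerup's inequality \cite[Lemma~1.4]{Haagerup}. Hence
\[ \frac{d}{2} = \exp\Big(-\sum_{k \ge 1} \frac{(a+b)^k}{k\,2^k}\Big), \]
where the series converges in norm and has trace zero. So \(R_d\) is invertible with determinant \(2\). Likewise, \(1-mc = -mc\,(1 - c^{-1}/m)\) is invertible with determinant \(m\). Thus \(R_A\) is invertible with determinant \(4m\).

For a finite quotient \(Q\) of \(F\), let \(P \in \Q Q\) be the average over the image of \(K\). In every unitary representation, \(P\) projects onto the \(K\)-fixed vectors. Write \(\C Q = V \oplus V^\perp\), where \(V\) is the sum of the isotypic components on which \((1-P)c\) is nilpotent, and set \(\beta(Q) = \dim V^\perp/|Q|\).

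\begin{proposition} \label{prop:compression}
We have \(\fk{Q} R_A \le (\fk{Q} R_d)^2 \, (16(m+1))^{\beta(Q)}\).
\end{proposition}

\begin{proof}
Write \(\det'\) for the product of the nonzero singular values. By strict convexity of the norm, \(\ker d = \ker d^* = \operatorname{im} P\). So \(d\) restricts to an automorphism of \(\ker P\). The operator \(A\) vanishes on \(\operatorname{im} P\) and equals \(d\,(1 - m(1-P)c)\,d\) on \(\ker P\). On \(V \cap \ker P\), the middle factor is unipotent, whence \(\det' A|_V = (\det' d|_V)^2\).

Since \((1-P)c\) has rational coefficients, \(V^\perp\) is defined over \(\Q\). So \(d^*d\) has an integral characteristic polynomial on \(V^\perp\), and \(\det' d|_{V^\perp} \ge 1\). Thus \(\det' d|_V \le \det' d\). On \(V^\perp\), we use \(\lVert A \rVert \le 16(m+1)\).
\end{proof}

Let \(\theta \colon F \to \Z\) be the exponent sum of \(c\). For a group \(H\), we write \(H(n) = [H,H]H^n\).

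\begin{proposition} \label{prop:labels}
Let \(J \trianglelefteq F\) have finite index and let \(n \ge 2\) be a multiple of the index. Set \(J_\ell = J \cap \theta^{-1}(\ell\Z)\). Then \(\beta(F/J_\ell(n)) \to 0\) as \(\ell \to \infty\).
\end{proposition}

\begin{proof}
The group \(F\) acts on \(\Omega = F/J \times \Z/\ell\), through \(\theta\) on the second factor, and all stabilizers equal \(J_\ell\). Label the edges \((\omega, g) \in \Omega \times \{a,b,c\}\) of the Schreier graph by independent uniformly distributed \(n\)-th roots of unity \(\chi(\omega,g)\). This defines a random representation \(\pi_\chi\) on \(\ell^2\Omega\) by
\[ \pi_\chi(g)\delta_\omega = \chi(\omega,g)\,\delta_{g\omega}. \]
The expected trace of \(\pi_\chi(w)\) is the number of vertices at which the word \(w\) traces out a loop that is null-homologous modulo \(n\). This number is \(|\Omega|\) for \(w \in J_\ell(n)\) and zero otherwise. So the sum of all \(\pi_\chi\) is a multiple of the regular representation of \(F/J_\ell(n)\). It thus suffices to show that \(\pi_\chi((1-P)c)\) is nilpotent with probability tending to one.

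The space \(\ell^2\Omega\) is the sum of \(\ell\) copies of \(\ell^2(F/J)\), which we call \emph{levels}. The element \(c\) maps each level to the next, while \(K\) preserves the levels. So \(P\) acts on level \(j\) by a projection \(P_j\) that depends only on the labels of the \(a\)- and \(b\)-edges of that level.

The size of each \(K\)-orbit in \(F/J\) divides \(n\). Using a Fourier matrix on each orbit, we find an orthogonal basis \(f_1, \dots, f_s\) of \(\ell^2(F/J)\) such that each \(f_i\) is supported on one orbit and takes \(n\)-th roots of unity as values there. A \(K\)-fixed vector has constant modulus on each orbit. So if all labels on an orbit are \(1\) except on a single \(a\)-edge, the orbit supports no nonzero fixed vector. If instead the support of \(f_i\) is labeled by \(\chi(\omega,g) = f_i(g\omega)/f_i(\omega)\), its fixed vectors are the multiples of \(f_i\). Hence suitable labels make \(P_j\) equal to zero, or to the projection \(\Pi_i\) onto \(\C f_i\) for any given \(i\).

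Now let \(\ell > ns\) and prescribe the labels on levels \(j, \dots, j+ns\) as follows. All \(c\)-edges have label \(1\), we have \(P_{j+ni} = \Pi_i\) for \(1 \le i \le s\), and \(P\) vanishes on the remaining levels. Since \(c^n\) acts trivially on \(F/J\), the operator \(((1-P)c)^{ns}\) maps level \(j\) to level \(j+ns\) by
\[ (1-\Pi_s) \cdots (1-\Pi_1) = 0. \]
So if this pattern occurs anywhere, \((1-P)c\) is nilpotent. The pattern has a positive probability independent of \(\ell\), and its occurrences on disjoint sets of levels are independent. The proposition follows.
\end{proof}

Next we realize these quotients inside quotients of a finitely generated, residually finite, large group \(G\). There is a finite index normal subgroup \(H\) that retracts onto a free subgroup \(\Phi = \langle h, c \rangle\) of rank two. Set \(c_j = h^j c h^{-j}\), \(a = c_1c^{-1}\), and \(b = c_2c^{-1}\). The homomorphism \(\Phi \to \Z/3\) with \(h \mapsto 1\) and \(c \mapsto 0\) has kernel \(\Phi_0\) with basis \(c, c_1, c_2, h^3\). So \(a,b,c\) freely generate a free factor \(F\) of \(\Phi_0\).

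Let \(N \trianglelefteq G\) be any finite index subgroup contained in \(H\). Let \(L \le N\) be the intersection of the kernels of all homomorphisms \(H \to H/N \times \Z/3\), and set
\[ n = [H:L], \qquad L_\ell = L \cap H(\ell), \qquad J = F \cap L. \]
We have \(F \cap L_\ell = J_\ell\), because \(a\) and \(b\) are commutators and \(c\) has order \(\ell\) modulo \(H(\ell)\). The subgroup \(L_\ell\) is fully invariant in \(H\), so it retracts onto \(L_\ell \cap \Phi\). The latter group lies in \(\Phi_0\), so it has \(J_\ell\) as a free factor by the Kurosh subgroup theorem. Thus \(J_\ell\) is a retract of \(L_\ell\), and therefore
\[ F \cap L_\ell(n) = J_\ell(n). \]
The subgroup \(L_\ell(n) \le N\) is normal and of finite index in \(G\). By Proposition~\ref{prop:labels}, the image of \(F\) in \(G/L_\ell(n)\) has arbitrarily small \(\beta\) for large \(\ell\).

Since \(N\) was arbitrary, we can inductively choose a residual chain \((G_i)\) with \(\beta(F/(F \cap G_i)) \to 0\). Proposition~\ref{prop:compression} and inequality \eqref{eq:limsup} for \(d\) now give
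\[ \limsup_{i \to \infty} \fk{G/G_i} R_{A_i} \le (\fk{G} R_d)^2 = 4. \]

The last assertion of Theorem~\ref{thm:invertible} follows from the next proposition. Its use of alternating groups is modeled on B.\,H.\,Neumann \cite{Neumann}.

\begin{proposition}
Let \((G_i)_{i \ge 0}\) be a residual chain in a countable group \(G = G_0\). Then \(G\) embeds in a two-generator residually finite group each of whose finite index normal subgroups meets \(G\) in some \(G_i\).
\end{proposition}

\begin{proof}
By a theorem of J.\,S.\,Wilson \cite{Wilson}, every countable residually finite group embeds in a two-generator residually finite group. So it suffices to find a countable residually finite overgroup with the stated property.

For \(i \ge 1\), let \(\Omega_i\) consist of \(6 \cdot i!\) copies of \(G/G_i\). On \(i!\) copies, each \(g \in G\) has an \(i!\)-th root: permute the copies cyclically and apply \(g\) upon return. Six copies of this root give \(g_i \in \operatorname{Alt}(\Omega_i)\). Let \(\widetilde G \le \prod_i \operatorname{Alt}(\Omega_i)\) be generated by \(S = \bigoplus_i \operatorname{Alt}(\Omega_i)\) and the elements \(g^{(k)}\), for \(g \in G\) and \(k \ge 1\), with coordinates \(g_i^{i!/k!}\) for \(i \ge k\) and \(1\) for \(i<k\). The map \(g \mapsto g^{(1)}\) embeds \(G\). Modulo \(S\), the element \(g^{(j)}\) is a \((k!/j!)\)-th power for all \(k \ge j\). So \(\widetilde G/S\) has no nontrivial finite quotient.

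Let \(N \trianglelefteq \widetilde G\) have finite index and let \(I\) be the set of \(i\) with \(\operatorname{Alt}(\Omega_i) \not\le N\). These simple groups meet \(N\) trivially. So \(I\) is finite and \(N\) centralizes them. Hence \(N\) lies in the kernel \(N_I\) of the projection to the coordinates in \(I\). The finite group \(N_I/N\) is a quotient of \(N_I/(N_I \cap S) \cong \widetilde G/S\), hence trivial. So \(N \cap G = G_{\max (I \cup \{0\})}\).
\end{proof}

\section{Failure of torsion and entropy approximation} \label{sec:torsion}

It remains to prove Theorem~\ref{thm:torsion}. Let \(A\) be as in Theorem~\ref{thm:main} and let \(Z\) be a finite presentation complex of \(G\). Attach a \(3\)-cell to \(Z \vee S^2\) along \(A\) times the class of the sphere, and let \(X\) be the universal covering of the result. Its cellular chain complex is the direct sum of that of \(\widetilde Z\) and of \(\Z G \xrightarrow{\cdot A} \Z G\) in degrees three and two. Therefore
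\begin{align*}
\rho^{(2)}(G \curvearrowright X) &= \rho^{(2)}(G \curvearrowright \widetilde Z) + \log \fk{G} R_A, \\
\rho^{(2)}(\{1\} \curvearrowright N \backslash X) &= \rho^{(2)}(\{1\} \curvearrowright N \backslash \widetilde Z).
\end{align*}
The number \(\rho^{(2)}(G \curvearrowright \widetilde Z)\) is finite by \eqref{eq:limsup}. The differentials of \(N \backslash \widetilde Z\) are integral matrices of uniformly bounded norm, so the second line is at most a constant times \([G:N]\). Neither quantity depends on \(A\). Choosing \(\fk{G} R_A\) large proves (i).

Since \(R_A\) is injective, B.\,Hayes's theorem \cite[Theorem~1.1]{Hayes} says that \(X_A\) has entropy \(\log \fk{G} R_A\) for every sofic approximation. A point with finite orbit is fixed by a finite index normal subgroup \(N\). The group of \(N\)-fixed points is dual to \(\Z(G/N)/\Z(G/N)A_N\), which is zero because the unipotent element \(A_N\) is a unit. This proves (ii).

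\begin{thebibliography}{99}

\bibitem{Austin} T.\,Austin, \emph{Rational group ring elements with kernels having irrational dimension}, Proc. Lond. Math. Soc. (3) \textbf{107} (2013), 1424--1448.

\bibitem{Baumslag} G.\,Baumslag, \emph{A finitely presented metabelian group with a free abelian derived group of infinite rank}, Proc. Amer. Math. Soc. \textbf{35} (1972), 61--62.

\bibitem{Boschheidgen} J.\,Boschheidgen, \emph{On limit eigenvalue distributions associated to residual chains of groups}, J. Operator Theory \textbf{92} (2024), 439--452.

\bibitem{Denes} J.\,D\'enes, \emph{The representation of a permutation as the product of a minimal number of transpositions, and its connection with the theory of graphs}, Publ. Math. Inst. Hungar. Acad. Sci. \textbf{4} (1959), 63--71.

\bibitem{Deninger-Schmidt} C.\,Deninger and K.\,Schmidt, \emph{Expansive algebraic actions of discrete residually finite amenable groups and their entropy}, Ergodic Theory Dynam. Systems \textbf{27} (2007), 769--786.

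\bibitem{Dicks-Schick} W.\,Dicks and T.\,Schick, \emph{The spectral measure of certain elements of the complex group ring of a wreath product}, Geom. Dedicata \textbf{93} (2002), 121--137.

\bibitem{Fuglede-Kadison} B.\,Fuglede and R.\,V.\,Kadison, \emph{Determinant theory in finite factors}, Ann. of Math. (2) \textbf{55} (1952), 520--530.

\bibitem{Grabowski:turing} \L.\,Grabowski, \emph{On Turing dynamical systems and the Atiyah problem}, Invent. Math. \textbf{198} (2014), 27--69.

\bibitem{Grabowski:large} \L.\,Grabowski, \emph{Group ring elements with large spectral density}, Math. Ann. \textbf{363} (2015), 637--656.

\bibitem{EPOCH} B.\,Guo, A.\,Mo, R.\,Li, and X.\,Deng, \emph{EPOCH: Reliable discovery through evidence-governed search} (2026), arXiv:2610.06986.

\bibitem{Haagerup} U.\,Haagerup, \emph{An example of a non nuclear \(C^*\)-algebra, which has the metric approximation property}, Invent. Math. \textbf{50} (1979), 279--293.

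\bibitem{Hayes} B.\,Hayes, \emph{Fuglede--Kadison determinants and sofic entropy}, Geom. Funct. Anal. \textbf{26} (2016), 520--606.

\bibitem{Hooper} P.\,K.\,Hooper, \emph{The undecidability of the Turing machine immortality problem}, J. Symbolic Logic \textbf{31} (1966), 219--234.

\bibitem{Kammeyer:book} H.\,Kammeyer, \emph{Introduction to \(\ell^2\)-invariants}, Lecture Notes in Math. 2247, Springer, 2019.

\bibitem{Kammeyer:counterexample} H.\,Kammeyer, \emph{A counterexample to the determinant approximation conjecture} (2026), arXiv:2609.15567.

\bibitem{Kerr-Li} D.\,Kerr and H.\,Li, \emph{Entropy and the variational principle for actions of sofic groups}, Invent. Math. \textbf{186} (2011), 501--558.

\bibitem{LMT} K.-J.\,Lange, P.\,McKenzie, and A.\,Tapp, \emph{Reversible space equals deterministic space}, J. Comput. System Sci. \textbf{60} (2000), 354--367.

\bibitem{Lueck:book} W.\,L\"uck, \emph{\(L^2\)-invariants: theory and applications to geometry and \(K\)-theory}, Springer, 2002.

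\bibitem{Lueck:growth} W.\,L\"uck, \emph{Approximating \(L^2\)-invariants and homology growth}, Geom. Funct. Anal. \textbf{23} (2013), 622--663.

\bibitem{Massey} J.\,L.\,Massey, \emph{Shift-register synthesis and BCH decoding}, IEEE Trans. Inform. Theory \textbf{15} (1969), 122--127.

\bibitem{Neumann} B.\,H.\,Neumann, \emph{Some remarks on infinite groups}, J. London Math. Soc. \textbf{12} (1937), 120--127.

\bibitem{Rehmann-Soule} U.\,Rehmann and C.\,Soul\'e, \emph{Finitely presented groups of matrices}, Algebraic \(K\)-theory (Evanston, 1976), Lecture Notes in Math. 551, Springer, 1976, 164--169.

\bibitem{Wilson} J.\,S.\,Wilson, \emph{Embedding theorems for residually finite groups}, Math. Z. \textbf{174} (1980), 149--157.

\end{thebibliography}

\end{document}
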